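\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\Set}[1]{\ensuremath{\mathcal{#1}}}
\newcommand{\Dfn}[1]{\emph{#1}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\eps}{\varepsilon}

\title[Edelman-Greene shapes and irreducible subvarieties]{Edelman-Greene
  shapes of random reduced words and irreducible subvarieties of
  Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We show that the Edelman-Greene shape of a uniformly random reduced
  word of an arbitrary permutation of $n$ letters is asymptotically
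  deterministic: deviations of order $n$ have probability
  exponentially small in $n^2$.  If the permutations converge to a
  permuton, the shapes converge to a limit that depends only on the
  permuton, and does so continuously.  There are analogous results for
  rc-graphs with a prescribed number of rows.

  Our main contribution is a theorem about the Grassmannian.  The
  Schubert expansion of the class of any irreducible subvariety, with
  each term weighted by its number of tableaux, is concentrated near a
  single Young diagram.
\end{abstract}

\section{Introduction}

\subsection{Fillings, rc-graphs and Edelman-Greene shapes}
Martin Rubey~\cite{Rubey}, and also Luis Serrano and Christian
Stump~\cite{SerranoStump}, identified the maximal $0$-$1$-fillings of
a moon polyomino that avoid long north-east chains with certain
rc-graphs.  The permutations that occur are vexillary.  This is what
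makes their bijections work: the correspondence of Paul Edelman and
Curtis Greene~\cite{EG} sends all reduced words of a vexillary
permutation to tableaux of one and the same shape.

The rc-graphs of an arbitrary permutation are still maximal fillings
with restricted chain lengths, the bound now depending on the
rectangle, see Theorem~\ref{thm:KM}.  However, the shape is no longer
constant.  Its distribution is given by the Schur expansion of Richard
Stanley's symmetric function~\cite{Stanley}.  Cara Monical, Benjamin
Pankow and Alexander Yong~\cite{MPY} showed that the sum of the
coefficients in this expansion is exponentially large on average.

In this article we prove that, asymptotically, \emph{every}
permutation behaves like a vexillary one.  By
Theorem~\ref{thm:words}, all but an exponentially small proportion of
its reduced words have nearly the same shape, and this shape has a
limit whenever the permutations have one.

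\subsection{Limit shapes and log-concavity}
Limit shapes of random Young diagrams go back to Benjamin Logan and
Larry Shepp~\cite{LS} and to Anatoly Vershik and Sergei
Kerov~\cite{VK}.  The results closest to ours concern products of
Schur functions, and thus direct sums of vexillary permutations.  They
are due to Philippe Biane~\cite{Biane} for the symmetric group, and to
Alexey Bufetov and Vadim Gorin~\cite{BG} for the unitary group.  For
the long permutation, Duncan Dauvergne~\cite{Dauvergne} determined the
limit of the entire wiring diagram.  Alejandro Morales, Greta Panova,
Leonid Petrov and Damir Yeliussizov~\cite{MPPY} found a limiting
permuton for non-reduced pipe dreams.  All of these results rest on
exact formulas.  The difficulty of doing without them in the reduced
case is discussed by David Anderson, Greta Panova and Leonid
Petrov~\cite{APP}.

We use irreducibility instead.  Allen Knutson, Thomas Lam and David
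Speyer~\cite{KLS} showed that each Stanley symmetric function is the
class of an irreducible subvariety of a Grassmannian.  Our main
result, Theorem~\ref{thm:main}, is a concentration inequality valid
for all such classes.  It therefore also applies to structure
constants of Schubert polynomials, see Corollary~\ref{cor:structure}.
It can be regarded as a new obstruction to representing a cohomology
class by an irreducible variety, in the spirit of the log-concavity
conditions of June Huh~\cite{Huh} for products of projective spaces.

The starting point is Andrei Okounkov's theorem~\cite{Okounkov} that
multiplicities in a coordinate ring are asymptotically log-concave;
see also his essay~\cite{Okounkov2}.  That theorem concerns a fixed
variety and large degree.  We need to control the coefficients of the
class itself, in varieties of growing dimension.  To pass from one to
the other we write the distribution of highest weights as a mixture of
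random matrix ensembles, one for each Young diagram.  The Weyl
dimension formula makes this mixture strictly log-concave in all
directions but one.  The remaining direction turns out to change the
number of cells of the diagram, which is fixed.

Two further ideas are borrowed.  The deduction of concentration from
the Pr\'ekopa-Leindler inequality follows Bernard
Maurey~\cite{Maurey}.  To compare permutations of different sizes in
Section~\ref{sec:words} we adapt the dilation argument that
Riddhipratim Basu, Shirshendu Ganguly and Allan Sly~\cite{BGS} used in
first passage percolation.

We stress that we obtain no formula for the limit shape, and that we
do not determine the limit of the wiring diagram.

\section{Definitions}

\subsection{Random shapes}
\begin{dfn}
  Let $\Set B_n$ be the set of partitions whose diagram fits into an
  $n\times n$ square; there are at most $4^n$ of them.  The
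  \Dfn{content} $\ct(\square)$ of the cell in row $i$ and column $j$
  is $j-i$.  The \Dfn{profile} of $\lambda\in\Set B_n$ is the function
  $\omega_\lambda$ on $[-1,1]$ which is linear between consecutive
  multiples of $1/n$, and for which $n\,\omega_\lambda(j/n)$ is the
  number of cells of content $j$.  We put
  $\|\lambda-\tilde\lambda\|=\max|\omega_\lambda-\omega_{\tilde\lambda}|$.
\end{dfn}
Profiles are $1$-Lipschitz and vanish at $\pm1$, so every sequence of
profiles has a uniformly convergent subsequence.  Moreover
$\int\omega_\lambda=|\lambda|/n^2$.

We write $f^\lambda$ for the number of standard tableaux of shape
$\lambda$.  In the argument of a symmetric function, $x^t$ stands for
$t$ variables equal to $x$.  The hook-content formula reads
\begin{equation}\label{eq:hook}
  s_\lambda(1^k)=\frac{f^\lambda}{|\lambda|!}
  \prod_{\square\in\lambda}\big(k+\ct(\square)\big).
\end{equation}

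\begin{dfn}
  Let $F=\sum_{\lambda\in\Set B_n}a_\lambda s_\lambda$ be non-zero and
  homogeneous, with $a_\lambda\geq0$.  For $k\geq n$ define
  probability distributions on $\Set B_n$ by
  \[
    P_k(\lambda)=\frac{a_\lambda s_\lambda(1^k)}{F(1^k)},\qquad
    P_\infty(\lambda)=\frac{a_\lambda f^\lambda}{\sum_\nu a_\nu f^\nu}.
  \]
  A partition of maximal probability is called a \Dfn{mode}.
\end{dfn}
By~\eqref{eq:hook}, $P_k$ tends to $P_\infty$ as $k\to\infty$.

\subsection{Fillings and rc-graphs}
We use matrix coordinates for cells, and put $[N]=\{1,\dots,N\}$.
\begin{dfn}
  An \Dfn{rc-graph} of $v\in S_N$ is a set of cells, called
  \Dfn{crosses}, with the following property: if we replace each cross
  $(i,j)$ by the transposition $s_{i+j-1}$ and read the rows from top
  to bottom, each from right to left, we obtain a reduced word of $v$.

  A \Dfn{chain} is a sequence of cells, each strictly above and
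  strictly to the right of its predecessor.  For a set $D$ of cells,
  $L_D(i,j)$ is the length of the longest chain in
  $([i]\times[j])\setminus D$.  The \Dfn{rank function} of $v$ is
  $r_v(i,j)=\#\{a\leq i: v(a)\leq j\}$.
\end{dfn}
Regard the cells of $D$ as the zeros of a filling.  The following
result of Allen Knutson and Ezra Miller then says that rc-graphs are
maximal fillings with restricted chain lengths.
\begin{thm}[{\cite[Theorem B]{KM}}]\label{thm:KM}
  A set $D\subseteq[N]^2$ contains an rc-graph of $v\in S_N$ if and
  only if $L_D\leq r_v$ on $[N]^2$.
\end{thm}

\begin{dfn}
  For $w\in S_n$, let $1^k\times w\in S_{k+n}$ be the permutation that
  fixes $1,\dots,k$ and maps $k+i$ to $k+w(i)$.  Let $\Set{RC}_k(w)$
  be the set of rc-graphs of $1^k\times w$ whose crosses lie in the
  first $k$ rows.  The \Dfn{Stanley symmetric function} is given by
  \[
    F_w(x_1,\dots,x_k)=\sum_{D\in\Set{RC}_k(w)}\ \prod_{(i,j)\in D}x_i.
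  \]
\end{dfn}
It is homogeneous of degree $\ell(w)$, the length of $w$, and has an
expansion $F_w=\sum_{\lambda\in\Set B_n}a_{w\lambda}s_\lambda$.  The
Edelman-Greene correspondence~\cite{EG} assigns a pair of tableaux of
equal shape to every reduced word of $w$, and to every element of
$\Set{RC}_k(w)$.  With the conventions of~\cite[Section~4]{Rubey}, we
call the conjugate of this partition the \Dfn{shape} of the word or
rc-graph.  There are $a_{w\lambda}f^\lambda$ reduced words and
$a_{w\lambda}s_\lambda(1^k)$ elements of $\Set{RC}_k(w)$ of shape
$\lambda$.  Thus, for $F=F_w$, the shape of a uniformly random reduced
word has distribution $P_\infty$, and that of a uniformly random
element of $\Set{RC}_k(w)$ has distribution $P_k$.

\subsection{Subvarieties of Grassmannians}
We work over $\mathbb C$.  The class of an irreducible closed
subvariety $Y\subseteq\Gr(k,N)$ is a non-zero, non-negative
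combination $\sum a_\lambda\sigma_\lambda$ of Schubert classes.  Here
$\lambda$ has at most $k$ parts, each at most $N-k$, and $|\lambda|$
is the codimension of $Y$.  We identify the class with the symmetric
function $\sum a_\lambda s_\lambda$.
\begin{thm}[{\cite{KLS}, see also \cite{Pawlowski}}]\label{thm:KLS}
  For every $w\in S_n$ there is an irreducible subvariety of
  $\Gr(n,2n)$ with class $F_w$.
\end{thm}

The \Dfn{cone} $X$ over $Y$ is the closure of the set of $k\times N$
matrices whose row span is a point of $Y$.  It is irreducible and
stable under $\GL_k$.  Let $H$ be the Hilbert series of $\mathbb C[X]$
for the grading by rows.  The \Dfn{multidegree} of $X$ is the
symmetric polynomial $C_X$ such that, for positive $x_i$ and
$t\to\infty$,
\begin{equation}\label{eq:multidegree}
  H(e^{-x_1/t},\dots,e^{-x_k/t})
  =t^{\dim X}\,\frac{C_X(x_1,\dots,x_k)+o(1)}{(x_1\cdots x_k)^N}.
\end{equation}
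It is the $\GL_k$-equivariant class of $X$.  Hence the class of $Y$ is
obtained from its Schur expansion by discarding the terms with
$\lambda_1>N-k$.

We need Okounkov's theorem in the following form.
\begin{thm}[{\cite{Okounkov}, see also \cite{KK}}]\label{thm:Okounkov}
  Let $A=\bigoplus_{\beta\in\mathbb N^k}A_\beta$ be a finitely
  generated graded domain of Krull dimension $q$ with
  $A_0=\mathbb C$.  As $t\to\infty$, the measures
  $t^{-q}\sum_\beta(\dim A_\beta)\,\delta_{\beta/t}$ converge vaguely
  to the image of a Lebesgue measure on a $q$-dimensional convex cone
  under a linear map.  In particular, the limit is supported on a
  hyperplane or has a log-concave density.
\end{thm}

\section{Irreducible Subvarieties and Schur Expansions}

Our main theorem is the following.
\begin{thm}\label{thm:main}
  For every $\eps>0$ there are $\gamma>0$ and $n_0$ with the following
  property.  Let $n\geq n_0$, let $F$ be the class of an irreducible
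  subvariety of $\Gr(n,2n)$, and let $n\leq k\leq\infty$.  Then
  \[
    P_k(\lambda)\,P_k(\tilde\lambda)\leq e^{-\gamma n^2}
    \quad\text{whenever}\quad\|\lambda-\tilde\lambda\|\geq\eps.
  \]
  Consequently, the partitions at distance at least $\eps$ from a mode
  have total probability at most $16^n e^{-\gamma n^2}$.
\end{thm}
The second statement follows from the first because a mode has
probability at least $4^{-n}$.  Irreducibility is essential, as a
union of two Schubert varieties shows.  Smaller Grassmannians are
covered by Lemma~\ref{lem:stable} below.

\begin{cor}\label{cor:structure}
  Let $u,w\in S_{2n}$.  For $\lambda\in\Set B_n$ let $c_\lambda$ be
  the coefficient of the Schubert polynomial $\mathfrak S_w$ in
  $\mathfrak S_u\cdot s_\lambda(x_1,\dots,x_n)$, and suppose that
  these are not all zero.  Then the conclusion of
  Theorem~\ref{thm:main} holds for the distribution proportional to
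  $c_\lambda s_\lambda(1^n)$.
\end{cor}
\begin{proof}
  Let $\lambda^\vee$ be the complement of $\lambda$ in the square.
  The push-forward to $\Gr(n,2n)$ of the class of the Richardson
  variety of $u$ and $w$ is $\sum c_\lambda\sigma_{\lambda^\vee}$.
  This is a multiple of the class of its image, which is irreducible.
  Complementation preserves both distances and $s_\lambda(1^n)$.
\end{proof}

The proof of Theorem~\ref{thm:main} is divided into five lemmas.  Let
$W=\{y\in\mathbb R^k: 0<y_1<\dots<y_k\}$ and
$\Delta(y)=\prod_{i<j}(y_j-y_i)$.

\begin{lem}\label{lem:log-concave}
  Let $Y\subseteq\Gr(k,k+z)$ be irreducible with class
  $\sum a_\lambda s_\lambda$, and put
  $p_j=p_j(\lambda)=z+j-\lambda_j$.  Then
  \[
    M(y)=\sum_\lambda a_\lambda
    \det\left(\frac{y_i^{p_j-1}}{(p_j-1)!}\right)_{1\leq i,j\leq k}
  \]
  is log-concave on $W$.  Moreover, the multidegree of the cone over
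  $Y$ equals $\sum a_\lambda s_\lambda(x_1,\dots,x_k)$.
\end{lem}
\begin{rmk}
  The second statement is known, compare~\cite{FNR}.  Here it comes
  for free.
\end{rmk}
\begin{proof}
  Let $X$ be the cone, and write $C_X=\sum b_\lambda s_\lambda$, so
  that $b_\lambda=a_\lambda$ if $\lambda_1\leq z$.  Let $U\subset\GL_k$
  be a maximal unipotent subgroup.  The ring $A=\mathbb C[X]^U$ is a
  finitely generated domain, graded by highest weights, and its field
  of fractions is $\mathbb C(X)^U$, see~\cite{Grosshans}.  Since $U$
  acts freely on matrices of rank $k$, the dimension of $A$ is
  $q=\dim X-\binom k2$.  Let $\pi$ be the limit measure in
  Theorem~\ref{thm:Okounkov}.  We list the parts of highest weights in
  increasing order, so that $\pi$ is supported on the closure of $W$.

  We have $H=\sum_\beta(\dim A_\beta)s_\beta$.  Multiply this identity
  by the Vandermonde determinant, substitute $e^{-x_i/t}$ for the
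  variables, divide by $t^q$ and let $t\to\infty$.  The passage to the
  limit is justified because
  $\sum_{|\beta|\leq t}\dim A_\beta=O(t^q)$.
  With~\eqref{eq:multidegree} and the bialternant formula we obtain
  \begin{equation}\label{eq:Laplace}
    \int\det\big(e^{-x_iy_j}\big)\,d\pi(y)
    =\pm\sum_\lambda b_\lambda\det\big(x_i^{-p_j(\lambda)}\big).
  \end{equation}
  The left hand side is the Laplace transform of the
  antisymmetrisation of $\pi$.  For $p\geq1$, the function $x^{-p}$ is
  the Laplace transform of $y^{p-1}/(p-1)!$ on $y>0$.  For $p\leq0$ it
  is the Laplace transform of a distribution supported at $0$.  All
  $p_j$ are positive precisely if $\lambda_1\leq z$.

  By uniqueness of the Laplace transform, $\pi$ has density $\pm M$ on
  $W$.  Each determinant in $M$ is positive on $W$, so the sign is
  $+$, and $\pi$ is not supported on a hyperplane.  Hence $\pi$ has a
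  log-concave density, which proves the first statement.  It also
  follows that $\pi$ gives no mass to the boundary of $W$.  Thus the
  terms with $\lambda_1\leq z$ account for the entire left hand side
  of~\eqref{eq:Laplace}, and the other $b_\lambda$ vanish.
\end{proof}

\begin{lem}\label{lem:stable}
  If $F$ is the class of an irreducible subvariety of $\Gr(k,k+z)$,
  then the same is true in $\Gr(k',k'+z')$ for all $k'\geq k$ and
  $z'\geq z$.
\end{lem}
\begin{proof}
  Appending an arbitrary column to the matrices in the cone does not
  change the multidegree.  By the second part of
  Lemma~\ref{lem:log-concave}, this gives an irreducible subvariety of
  $\Gr(k,k+z+1)$ with class $F$.  To increase $k$, do the same in the
  dual Grassmannian, where all partitions are conjugated.
\end{proof}

From now on $k\geq n$ is finite and $z=2n$, so that
$p_j=2n+j-\lambda_j>n$ for $\lambda\in\Set B_n$.  By Andr\'eief's
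identity, for arbitrary positive $p_1,\dots,p_k$,
\begin{equation}\label{eq:Andreief}
  \int_W\Delta(y)\det\big(y_i^{p_j-1}\big)e^{-\sum y_i}\,dy
  =\det\big(\Gamma(p_j+i-1)\big)=\Delta(p)\prod_j\Gamma(p_j).
\end{equation}
Let $\rho_\lambda$ be the probability density on $W$ proportional to
the integrand.  Densities of this kind describe the singular values of
triangular Gaussian matrices, see Dimitris Cheliotis~\cite{Cheliotis}.
For $y,\tilde y\in W$ put
\[
  J(y,\tilde y)=\sum_{i<j}
  \left(\frac{(y_j-y_i)-(\tilde y_j-\tilde y_i)}
             {(y_j-y_i)+(\tilde y_j-\tilde y_i)}\right)^2 .
\]

\begin{lem}\label{lem:two-sets}
  Let $F$ be as in Theorem~\ref{thm:main}.  Let
  $E,\tilde E\subseteq W$ be Borel sets with $\rho_\lambda(E)\geq1/2$
  and $\rho_{\tilde\lambda}(\tilde E)\geq1/2$, and let $J_0$ be the
  infimum of $J$ on $E\times\tilde E$.  Then
  $P_k(\lambda)P_k(\tilde\lambda)\leq4e^{-J_0}$.
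\end{lem}
\begin{proof}
  By Weyl's formula, $\Delta(p)$ equals $s_\lambda(1^k)$ times a
  factor depending only on $k$.  Hence the mixture
  $\rho=\sum_\lambda P_k(\lambda)\rho_\lambda$ is proportional to
  $\Delta(y)M(y)e^{-\sum y_i}$.  By Lemmas~\ref{lem:stable}
  and~\ref{lem:log-concave}, $M$ is log-concave.  For positive $a,b$
  and $s=(a-b)/(a+b)$ we have
  $\frac{a+b}2=\sqrt{ab}\,(1-s^2)^{-1/2}\geq\sqrt{ab}\,e^{s^2/2}$.
  Applying this to each factor of $\Delta$ gives
  \[
    \rho\Big(\frac{y+\tilde y}2\Big)\geq
    e^{J(y,\tilde y)/2}\sqrt{\rho(y)\rho(\tilde y)}.
  \]
  The Pr\'ekopa-Leindler inequality now yields
  $\rho(E)\rho(\tilde E)\leq e^{-J_0}$.  Finally,
  $\rho(E)\geq P_k(\lambda)/2$ and
  $\rho(\tilde E)\geq P_k(\tilde\lambda)/2$.
\end{proof}

It remains to show that $\rho_\lambda$ and $\rho_{\tilde\lambda}$ can
be told apart by the differences of their coordinates.  When $k$ is
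much larger than $n$, the partition is only visible in the smallest
coordinates.  We therefore rescale by $\hat y_i=ky_i/n^2$ and use
negative moments.  We compute them by shifting exponents, as
in~\cite{GorinSun}.

\begin{lem}\label{lem:moments}
  Consider a sequence of triples $(n,k,\lambda)$ with $n\to\infty$,
  $n/k\to\theta\in[0,1]$ and $\omega_\lambda\to\omega$.  Put
  \[
    \Phi(\xi)=\Big(\theta+\frac1{2-\xi}\Big)
    \exp\int_{-1}^1\frac{\omega(x)\,dx}{(2-\xi-x)^2}.
  \]
  Then there is a measure $\nu$ on $(0,\infty)$ of total mass
  $1/\theta\in[1,\infty]$, whose transform
  $S(\zeta)=\int d\nu(x)/(x-\zeta)$ satisfies
  \begin{equation}\label{eq:S}
    S\big(\xi/\Phi(\xi)\big)=\Phi(\xi)-\theta\qquad(\xi\leq0).
  \end{equation}
  Let $Q$ be its quantile function, defined on $(0,1/\theta)$.  There
  are sets $E_n\subseteq W$, with $\rho_\lambda(E_n)\geq1/2$ for large
  $n$, such that for every choice of points $y\in E_n$ we have
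  $\hat y_{\lceil\alpha n\rceil}\to Q(\alpha)$ at all continuity
  points $\alpha$ of $Q$.
\end{lem}
\begin{proof}
  Fix $r\geq1$ and let $n$ be large.  Multiplying
  $\det(y_i^{p_j-1})$ by $\sum_iy_i^{-r}$ gives the sum of the $k$
  determinants in which one $p_j$ is replaced by $p_j-r$.
  By~\eqref{eq:Andreief}, the expectation under $\rho_\lambda$ is
  \[
    \mathbb E\sum_iy_i^{-r}=\sum_j\frac1{(p_j-1)\cdots(p_j-r)}
    \prod_{i\neq j}\frac{p_j-r-p_i}{p_j-p_i}.
  \]
  Put $\psi(u)=\prod_i(p_i-u)/(p_i-u-1)$, and consider
  \[
    R(u)=\prod_{s=1}^r\frac{\psi(u-s)}{u-s}
    =\frac1{(u-1)\cdots(u-r)}\prod_i\frac{u-r-p_i}{u-p_i}.
  \]
  The residue of $R$ at $p_j$ is $-r$ times the $j$-th summand above.
  The sum of all finite residues is $1$ if $r=1$, and $0$ otherwise.
  Therefore
  \[
    \mathbb E\sum_iy_i^{-r}
    =\frac1{2\pi i\,r}\oint_{|u|=n/2}R(u)\,du-\delta_{r,1}.
  \]
  Adding the cells of $\lambda$ one at a time shows that
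  \[
    \psi(u)=\frac{2n+k-u}{2n-u}\prod_{\square\in\lambda}
    \Big(1-\frac1{(2n-u-\ct(\square))^2}\Big)^{-1}.
  \]
  Hence $\frac nk\psi(n\xi)\to\Phi(\xi)$ uniformly for $|\xi|\leq3/4$,
  and
  \[
    \mathbb E\,\frac1n\sum_i\hat y_i^{-r}\longrightarrow
    m_r:=\frac1r[\xi^{r-1}]\Phi(\xi)^r-\theta\,\delta_{r,1}.
  \]

  To bound the variance, write
  $\det(y_i^{p_j-1})=\det(y_i^{p_j-n-1})\prod_iy_i^n$.  The second
  determinant is log-concave, by Lemma~\ref{lem:log-concave} for the
  Schubert variety of $\lambda$ in $\Gr(k,k+n)$.  So the Hessian of
  $-\log\rho_\lambda$ dominates the diagonal matrix with entries
  $n/y_i^2$.  The inequality of Herm Jan Brascamp and Elliott
  Lieb~\cite{BL} gives
  \[
    \operatorname{Var}\sum_i\hat y_i^{-r}
    \leq\frac{r^2}n\,\mathbb E\sum_i\hat y_i^{-2r}=O(1).
  \]
  Thus $\frac1n\sum\hat y_i^{-r}\to m_r$ in probability for every $r$.
  Let $E_n$ be the set on which these moments are within $1/r_n$ of
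  their limits for all $r\leq r_n$.  If $r_n\to\infty$ slowly enough,
  then $\rho_\lambda(E_n)\geq1/2$ for large $n$.

  Now choose any $y\in E_n$.  The numbers $m_r$ grow at most
  exponentially.  Hence the measures
  $\frac1n\sum_i\hat y_i^{-1}\delta_{1/\hat y_i}$ converge weakly to
  the compactly supported measure $\sigma$ on $[0,\infty)$ with
  moments $m_1,m_2,\dots$.  Put
  $S(\zeta)=\int d\sigma(t)/(1-\zeta t)=\sum_{r\geq1}m_r\zeta^{r-1}$.
  Lagrange inversion gives~\eqref{eq:S} for small $\xi$, and then for
  all $\xi\leq0$ by analyticity.

  As $\xi\to-\infty$, the point $\zeta=\xi/\Phi(\xi)$ tends to
  $-\infty$, and \eqref{eq:S} shows that $S(\zeta)\to0$ and
  $-\zeta S(\zeta)\to1/\theta$.  By the first limit, $\sigma$ has no
  atom at $0$.  So $S$ is the transform of the image $\nu$ of
  $t^{-1}d\sigma(t)$ under $t\mapsto1/t$.  By the second limit, $\nu$
  has total mass $1/\theta$.  Finally,
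  $\frac1n\#\{i:\hat y_i\leq x\}\to\nu((0,x])$ whenever $x$ is not an
  atom of $\nu$, and the convergence of quantiles follows.
\end{proof}

The function $J$ does not detect translations of $y$.  These are ruled
out by the size of the partition:
\begin{lem}\label{lem:translation}
  Let $\omega$ and $\tilde\omega$ be limits of profiles with
  $\int\omega=\int\tilde\omega$, and let $\nu$ and $\tilde\nu$ be the
  corresponding measures for the same $\theta$.  If $\tilde\nu$ is a
  translate of $\nu$, then $\omega=\tilde\omega$.
\end{lem}
\begin{proof}
  Suppose that $\tilde S(\zeta)=S(\zeta-\tau)$ for all sufficiently
  negative $\zeta$.  The functions $\Phi$ and $\tilde\Phi$ are
  strictly increasing on $(-\infty,0]$, with limit $\theta$ at
  $-\infty$.  So for sufficiently negative $\xi$ there is a
  $\tilde\xi$ with $\tilde\Phi(\tilde\xi)=\Phi(\xi)$, and
  $\tilde\xi\to-\infty$ with $\xi$.  Since $S$ is strictly increasing,
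  \eqref{eq:S} gives $\tilde\xi/\Phi(\xi)-\tau=\xi/\Phi(\xi)$.  In
  other words,
  \[
    \tilde\Phi\big(\xi+\tau\Phi(\xi)\big)=\Phi(\xi).
  \]
  Let $\xi\to-\infty$.  We have
  $\tilde\Phi'(\xi)=\xi^{-2}+O(|\xi|^{-3})$, and $\Phi$ is bounded.
  Therefore
  \[
    \Phi(\xi)-\tilde\Phi(\xi)
    =\tau\,\Phi(\xi)\big(\xi^{-2}+O(|\xi|^{-3})\big).
  \]
  On the other hand, $\int\omega=\int\tilde\omega$ implies
  $\tilde\Phi(\xi)/\Phi(\xi)=1+O(|\xi|^{-3})$.  Thus $\tau=0$ and
  $\Phi=\tilde\Phi$.  Expanding $\log(\Phi/\tilde\Phi)$ at infinity,
  we see that $\omega$ and $\tilde\omega$ have the same moments.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  It suffices to consider finite $k$, because $P_k\to P_\infty$.  If
  the theorem fails for some $\eps$, there is a sequence of examples
  with $n\to\infty$, $\|\lambda-\tilde\lambda\|\geq\eps$ and
  $P_k(\lambda)P_k(\tilde\lambda)\geq e^{-o(n^2)}$.  In particular
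  $|\lambda|=|\tilde\lambda|$.  Passing to a subsequence, we may
  assume that $n/k\to\theta$ and that the profiles converge to
  $\omega$ and $\tilde\omega$.  These functions are distinct and have
  the same integral.

  Take $Q,E_n$ and $\tilde Q,\tilde E_n$ from Lemma~\ref{lem:moments}.
  By Lemma~\ref{lem:two-sets} there are $y\in E_n$ and
  $\tilde y\in\tilde E_n$ with $J(y,\tilde y)=o(n^2)$.  By
  Lemma~\ref{lem:translation} there are common continuity points
  $\alpha<\beta$ of $Q$ and $\tilde Q$ with
  \[
    Q(\beta)-Q(\alpha)\neq\tilde Q(\beta)-\tilde Q(\alpha).
  \]
  The terms of $J$ are invariant under the rescaling
  $y\mapsto\hat y$, and the coordinates are increasing.  Hence there
  is a $\delta>0$ such that, for large $n$, every term with
  $|i/n-\alpha|<\delta$ and $|j/n-\beta|<\delta$ is at least $\delta$.
  So $J(y,\tilde y)\geq\delta^3n^2$, a contradiction.
\end{proof}

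\section{Applying the theorem to reduced words}
\label{sec:words}

A \Dfn{permuton} is a probability measure $\mu$ on $[0,1]^2$ with
uniform marginals.  Permutations $w\in S_n$, with $n\to\infty$,
\Dfn{converge} to $\mu$ if
$r_w(\lfloor nx\rfloor,\lfloor ny\rfloor)/n$ tends uniformly to
$\mu([0,x]\times[0,y])$.  Every permuton is such a limit.

\begin{thm}\label{thm:words}\leavevmode
  \begin{enumerate}
  \item For every $\eps>0$ there is a $\gamma>0$ such that the
    following holds for all large $n$ and all $w\in S_n$.  With
    probability at least $1-e^{-\gamma n^2}$, the shape of a uniformly
    random reduced word of $w$ is within distance $\eps$ of a mode.
    The same is true for a uniformly random element of
    $\Set{RC}_k(w)$, for any $k\geq n$.
  \item There is a continuous map $\mu\mapsto\omega_\mu$ from
    permutons to $C[-1,1]$ with the following property.  If
    $w\in S_n$ converges to $\mu$, then the profile of the shape of a
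    uniformly random reduced word of $w$ converges uniformly to
    $\omega_\mu$, in probability.  For each integer $\kappa\geq2$
    there is such a map for $\Set{RC}_{\kappa n}(w)$, too.
  \end{enumerate}
\end{thm}
\begin{rmk}
  Uniformly random permutations converge to Lebesgue measure.  Hence a
  random reduced word of a random permutation has a deterministic
  limit shape, of area $1/4$.  We do not know this curve.
\end{rmk}

The first part is immediate from Theorems~\ref{thm:KLS}
and~\ref{thm:main}.  For the second part we must show that the
profiles of the modes converge.  We do so by recovering them from a
weighted count of rc-graphs.

Fix an integer $\kappa\geq2$, and real numbers $\eps\in[0,1]$ and
$x\in[1/2,2]$.  For $w\in S_n$ put $k=\kappa n$, $N=k+n$,
$t=\lfloor\eps n\rfloor$, and
\[
  Z(w)=F_w(x^t,1^{k-t}).
\]
This is the total weight of $\Set{RC}_k(w)$, where the \Dfn{weight} of
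a set of crosses has a factor $x$ for each cross in the first $t$
rows.  Implied constants may depend on $\kappa$.

\begin{prop}\label{prop:free-energy}
  If $w\in S_n$ converges to $\mu$, then $n^{-2}\log Z(w)$ converges
  to a limit that does not depend on the choice of the sequence.
\end{prop}

We begin with two simple estimates.  For $\nu\in\Set B_n$ and
$m\geq n$, formula~\eqref{eq:hook} gives
\[
  1\leq\frac{s_\nu(1^{m+1})}{s_\nu(1^m)}
  =\prod_{i=1}^n\frac{m+1-i+\nu_i}{m+1-i}\leq\binom{2n}n\leq4^n.
\]
By the branching rule, appending a variable equal to $1$ therefore
multiplies $F_w(x^t,1^m)$ by a factor between $1$ and $4^n$.  Also, a
row of an element of $\Set{RC}_k(w)$ has at most $n$ crosses, so
changing its weight from $1$ to $x$ costs a factor of at most $2^n$.
In particular, appending $s$ fixed points to $w$ changes $\log Z(w)$
by $O(s(n+s))$.

Call $D\subseteq[k]\times[N]$ \Dfn{$d$-admissible} for $w$ if
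$L_D\leq r_{1^k\times w}+d$ on $[N]^2$.  The next lemma says that
small violations of the chain conditions do not matter.
\begin{lem}\label{lem:robust}
  There is an increasing function $\eta$, with $\eta(s)\to0$ as
  $s\to0$, such that the following holds for $d\leq N$.  Every
  $d$-admissible set has at least $\ell(w)-4dN$ elements.  The
  $d$-admissible sets with at most $\ell(w)+e$ elements have total
  weight at most
  \[
    Z(w)\exp\Big(N^2\,\eta\Big(\frac{e+dN}{N^2}\Big)\Big).
  \]
\end{lem}
\begin{proof}
  Let $D$ be $d$-admissible.  Insert $d$ new rows at the top of the
  square $[N]^2$, and $d$ new columns after column $k$, and fill all
  of them with crosses.  This gives $D^+\subseteq[N+d]^2$ with
  $|D^+|\leq|D|+4dN$.  Let $v=1^{k+d}\times w$.  If $i\leq k+d$ or
  $j\leq k+d$, then $r_v(i,j)=\min(i,j)\geq L_{D^+}(i,j)$.  Otherwise
  \[
    L_{D^+}(i,j)=L_D(i-d,j-d)\leq r_{1^k\times w}(i-d,j-d)+d=r_v(i,j).
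  \]
  By Theorem~\ref{thm:KM}, $D^+$ contains an rc-graph $E$ of $v$.
  This proves the first claim.

  Each cross $(i,j)$ of $E$ has $i+j\leq k+d+n$.  Each cell of $D^+$
  below row $k+d$ has $j>k\geq n$.  Hence $E\in\Set{RC}_{k+d}(w)$.  If
  $|D|\leq\ell(w)+e$, then $D^+$ is obtained from $E$ by adding at
  most $e'=e+4dN$ cells.  So each $E$ arises from at most
  $\sum_{s\leq e'}\binom{4N^2}s$ sets $D$.  Assign the weight $x$ to
  the rows $d+1,\dots,d+t$.  Then the weights of $D$ and $E$ differ by
  a factor of at most $2^{e'}$.  The total weight of all $E$ is
  $F_w(x^t,1^{k+d-t})\leq4^{nd}Z(w)$, and the second claim follows.
\end{proof}

Suppose that $u,w\in S_n$ satisfy $|r_u-r_w|\leq d$.  Every element of
$\Set{RC}_k(u)$ is $d$-admissible for $w$, and vice versa.  The first
claim of the lemma gives $\ell(u)\leq\ell(w)+4dN$, and then the second
gives
\begin{equation}\label{eq:continuity}
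  \log Z(u)\leq\log Z(w)+N^2\,\eta(5d/N).
\end{equation}

To compare different sizes we need the following standard consequence
of Rademacher's theorem.  A function is \Dfn{$\delta$-flat} on a
square of side $m$ if it differs there by at most $\delta m$ from the
affine function that agrees with it at the north-west, north-east and
south-west corners.
\begin{lem}\label{lem:flat}
  For all $\delta>0$ and $K$ there is a $T$ with the following
  property.  Consider $K$ functions on $[0,\kappa]\times[0,\kappa+1]$
  that are $1$-Lipschitz in each variable.  Then there is an $s\leq T$
  with $2^{-s}\leq\delta$, such that all these functions are
  $\delta$-flat on all but a proportion $\delta$ of the dyadic squares
  of side $2^{-s}$.
\end{lem}
\begin{proof}
  The functions are differentiable almost everywhere.  So for a fixed
  $K$-tuple, every large $s$ works, even with $\delta/2$-flatness.
  Such an $s$ then works in a uniform neighbourhood of the tuple.  The
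  space of tuples vanishing at the origin is compact.
\end{proof}

Let $w\otimes1_c\in S_{cn}$ be obtained from $w$ by replacing each $1$
of the permutation matrix with an identity matrix of size $c$, as
in~\cite{MPP}.  It has length $c^2\ell(w)$, and
$r_{w\otimes1_c}(ci,cj)=c\,r_w(i,j)$.
\begin{lem}[Dilation]\label{lem:dilation}
  For every $\eps'>0$ there is a $T$ such that, for all large $n$
  divisible by $2^T$, all $w\in S_n$ and all $c\geq1$,
  \[
    \log Z(w\otimes1_c)\geq c^2\big(\log Z(w)-\eps'n^2\big).
  \]
\end{lem}
\begin{proof}
  Let $K$ be a large power of $2$ and $\delta=1/K$, and take $T$ from
  Lemma~\ref{lem:flat}.  Let $D\in\Set{RC}_k(w)$ and
  $a\in\{n/K,2n/K,\dots,n\}$.  For $0\leq i\leq k$ and
  $0\leq j\leq N$, let $h_a(i,j)$ be the length of the longest chain
  avoiding $D$ in the rows $i+1,\dots,k+a$ and the columns
  $1,\dots,j$.  Extend $h_a$ bilinearly to real arguments.  It is
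  $1$-Lipschitz in each variable, weakly decreasing in $i$ and weakly
  increasing in $j$.  It satisfies
  \[
    h_a(k,j)=\min(a,j)\quad\text{and}\quad
    h_a(0,j)\leq r_{1^k\times w}(k+a,j).
  \]
  Since chains can be concatenated, a chain avoiding $D$ in
  $(i,i']\times(j',j]$ has length at most
  \begin{equation}\label{eq:potential}
    h_a(i,j)-h_a(i',j').
  \end{equation}

  Lemma~\ref{lem:flat}, rescaled by $n$, divides $[k]\times[N]$ into
  square \Dfn{tiles} of side $m=2^{-s}n\leq\delta n$.  A tile is
  \Dfn{good} if all $h_a$ are $\delta$-flat on it.  The other tiles
  have total area $O(\delta)n^2$.  The \Dfn{type} of $D$ consists of
  $s$, the set of good tiles, the values of the $h_a$ at all corners
  of tiles, and the number of crosses in each tile.  The number of
  types is polynomial in $n$.

  Let $\Set D$ be the set of rc-graphs of a type of maximal total
  weight.  Fix $D_0\in\Set D$, with functions $H_a$ and with $b$
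  crosses in the first $t$ rows.  Every member of $\Set D$ has
  $b+O(\delta)n^2$ crosses in these rows.  So, for large $n$,
  $|\Set D|\,x^b\geq Z(w)e^{-O(\delta)n^2}$.

  We now build sets $B\subseteq[ck]\times[cN]$ by replacing each tile
  with a \Dfn{block} of side $cm$.  If the tile is not good, its block
  is filled with crosses.  If it is good, its block is a $c\times c$
  array of copies of the tile.  Each copy is filled, independently of
  the others, with the restriction to the tile of some member of
  $\Set D$.  This produces at least
  $(|\Set D|\,2^{-O(\delta)n^2})^{c^2}$ sets.  Each has at most
  $c^2(\ell(w)+O(\delta)n^2)$ crosses, of which $c^2(b+O(\delta)n^2)$
  lie in the first $\lfloor\eps cn\rfloor$ rows.  Their total weight
  is thus at least $(Z(w)e^{-O(\delta)n^2})^{c^2}$.  By
  Lemma~\ref{lem:robust}, it suffices to show that every $B$ is
  $d$-admissible for $w\otimes1_c$ with $d=O(\delta)cn$.

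  Consider a chain avoiding $B$ in $[c(k+a)]\times[cj]$.  Represent it
  by a lattice path from $(c(k+a),0)$ to $(0,cj)$ with steps north,
  east and north-east, the diagonal steps being the cells of the
  chain.  Let $(ck,j_0)$ be its first point on the line $i=ck$.  Up to
  this point there are at most $\min(ca,j_0)=cH_a(k,j_0/c)$ diagonal
  steps.  Cut the remainder into at most $2N/m$ pieces, each contained
  in one block.  We claim that a piece from $P$ to $P'$ has at most
  \[
    c\big(H_a(P'/c)-H_a(P/c)\big)+6c\delta m
  \]
  diagonal steps.

  If the tile is not good, there are no diagonal steps, and the claim
  follows from the monotonicity of $H_a$.  If it is good, the
  functions $h_a$ of all members of $\Set D$ are within $\delta m$ of
  the same affine function on the tile.  Let $g$ be its linear part.
  The piece passes through at most $2c$ copies of the tile.
  By~\eqref{eq:potential}, the number of diagonal steps in each copy
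  exceeds the value of $g$ on the displacement by at most $2\delta m$.
  The total is therefore at most $g(P'-P)+4c\delta m$.  Replacing $g$
  by the increment of $H_a$ costs another $2c\delta m$, which proves
  the claim.

  Summing over the pieces, we find
  \[
    L_B\big(c(k+a),cj\big)\leq c\,r_{1^k\times w}(k+a,j)+12\delta cN.
  \]
  The conditions for rows $i\leq ck$ are vacuous.  Every other
  position is within distance $c\delta n$ of one of those just
  considered, and both $L_B$ and the rank function are $1$-Lipschitz
  in each variable.  So $B$ is admissible as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:free-energy}]
  Let $w\in S_n$ and $w'\in S_{n'}$ run through two sequences
  converging to $\mu$, and let $\eps'>0$.  Appending a bounded number
  of fixed points, we may assume that $2^T$ divides $n$.  Put
  $c=\lfloor n'/n\rfloor$, and let $u\in S_{n'}$ be $w\otimes1_c$ with
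  $n'-cn$ fixed points appended.  If first $n'\to\infty$ and then
  $n\to\infty$, the quantity $\max|r_u-r_{w'}|/n'$ tends to $0$.
  Lemma~\ref{lem:dilation} and~\eqref{eq:continuity} therefore give
  \[
    \liminf\frac{\log Z(w')}{n'^2}\geq
    \limsup\frac{\log Z(w)}{n^2}-\eps'.
  \]
  Since $\eps'$ and the two sequences are arbitrary, the proposition
  follows.
\end{proof}

To recover the shape from $Z$ we use a result of Alice Guionnet and
Myl\`ene Ma\"ida on spherical integrals of rank one.  We quote its
translation to Schur functions, for which see also~\cite{GP}
and~\cite{BG}.
\begin{thm}[\cite{GM}]\label{thm:GM}
  There is an open interval $I\subseteq[1/2,2]$ containing $1$ with
  the following property.  Let $k\to\infty$, and let $\lambda$ run
  through partitions in $\Set B_k$ such that
  $\frac1k\sum_{j=1}^k\delta_{(\lambda_j+k-j)/k}$ converges weakly to
  a measure $\mathfrak m$.  Then for $x\in I$,
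  \[
    \frac1k\log\frac{s_\lambda(x,1^{k-1})}{s_\lambda(1^k)}
    \longrightarrow G_{\mathfrak m}(x)
    :=\int_0^{\log x}R_{\mathfrak m}(s)\,ds+\log\frac{\log x}{x-1},
  \]
  where $R_{\mathfrak m}$ is the $R$-transform.  In particular,
  $G_{\mathfrak m}$ determines $\mathfrak m$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:words}(2)]
  Let $w$ converge to $\mu$.  We first treat $k=\kappa n$.  Let
  $\lambda^\kappa$ be a mode of $P_k$ for $F_w$.  Pass to a
  subsequence along which its profile converges, say to $\omega$.  The
  corresponding measure $\mathfrak m$ depends only on $\omega$ and
  $\kappa$, and it determines $\omega$.  Fix $x\in I$ and put
  $G=\kappa\,G_{\mathfrak m}(x)$.  By
  Proposition~\ref{prop:free-energy}, applied to $x$ and to $1$, the
  limit
  \[
    \Lambda(\eps)=\lim\frac1{n^2}\log\sum_\lambda P_k(\lambda)\,
    \frac{s_\lambda(x^t,1^{k-t})}{s_\lambda(1^k)},
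    \qquad t=\lfloor\eps n\rfloor,
  \]
  exists and does not depend on the sequence converging to $\mu$.  We
  claim that $\Lambda(\eps)/\eps\to G$ as $\eps\to0$.

  Let $\eps'>0$.  There is a $\delta>0$ such that, for large $n$ in
  the subsequence,
  \[
    \Big|\frac1n\log\frac{s_\nu(x,1^{k'-1})}{s_\nu(1^{k'})}-G\Big|
    \leq\eps'
  \]
  whenever $\|\nu-\lambda^\kappa\|\leq2\delta$ and
  $k-\delta n\leq k'\leq k$.  Indeed, a sequence of counterexamples
  with $\delta\to0$ would contradict Theorem~\ref{thm:GM}.

  Let $\eps\leq\delta$ and $\|\lambda-\lambda^\kappa\|\leq\delta$.
  Removing a horizontal strip changes the profile by at most $1/n$.
  We remove the variables $x$ one at a time, using the branching rule
  \[
    s_\nu(x^i,1^{k-t})=\sum_{\nu'}x^{|\nu|-|\nu'|}\,
    s_{\nu'}(x^{i-1},1^{k-t}),
  \]
  where $\nu/\nu'$ runs over horizontal strips.  Induction on $i$
  shows that $s_\lambda(x^t,1^{k-t})/s_\lambda(1^k)$ lies between
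  $e^{tn(G-\eps')}$ and $e^{tn(G+\eps')}$.

  For all other $\lambda$ this ratio is at most $2^{tn}$.  By the
  first part of the theorem, these $\lambda$ have total probability at
  most $e^{-\gamma n^2}$, where $\gamma$ depends only on $\delta$.
  Hence $|\Lambda(\eps)-\eps G|\leq\eps\eps'$ for small $\eps$, which
  proves the claim.  Thus $G_{\mathfrak m}$, and with it $\omega$,
  depends only on $\mu$ and $\kappa$.  So the profile of
  $\lambda^\kappa$ converges along the whole sequence.

  Now let $\lambda^\infty$ be a mode of $P_\infty$.
  By~\eqref{eq:hook}, the ratio $P_k(\lambda)/P_\infty(\lambda)$ is
  proportional to $\prod_\square(1+\ct(\square)/k)$.  This product
  lies between $(1-1/\kappa)^{n^2}$ and $(1+1/\kappa)^{n^2}$.
  Therefore
  \[
    P_\infty(\lambda^\kappa)\,P_\infty(\lambda^\infty)
    \geq16^{-n}e^{-3n^2/\kappa}.
  \]
  By Theorem~\ref{thm:main},
  $\limsup_n\|\lambda^\kappa-\lambda^\infty\|$ tends to $0$ as
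  $\kappa\to\infty$.  It follows that the profile of $\lambda^\infty$
  also converges, to a limit $\omega_\mu$ depending only on $\mu$.

  In both cases, convergence in probability follows from the first
  part of the theorem.  Finally, suppose that $\mu_i\to\mu$.  Choose
  permutations of increasing size, the $i$-th being within $1/i$ of
  $\mu_i$ and having a mode whose profile is within $1/i$ of
  $\omega_{\mu_i}$.  These permutations converge to $\mu$, so
  $\omega_{\mu_i}\to\omega_\mu$.  The same argument applies for finite
  $\kappa$.
\end{proof}

\end{document}
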